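\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\R{\mathbb R}\def\T{\mathbb T}\def\E{\mathbb E}
\def\cD{\mathcal D}\def\cR{\mathcal R}\def\cL{\mathcal L}\def\cB{\mathcal B}
\def\bs{\boldsymbol}
\def\F{{\bs F}}\def\x{{\bs x}}\def\y{{\bs y}}\def\z{{\bs z}}
\def\h{{\bs h}}\def\bk{{\bs k}}\def\bl{{\bs\ell}}\def\bu{{\bs u}}
\def\bv{{\bs v}}\def\ba{{\bs a}}\def\al{{\bs\alpha}}\def\bt{{\bs\theta}}
\def\le{\leqslant}\def\ge{\geqslant}\def\eps{\varepsilon}

\begin{document}
\title[Weyl's inequality over primes and differing degrees]
{Weyl's inequality over primes\\ and forms of differing degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\F$ be a nonsingular system of $R$ integral forms in $n$ variables, of arbitrary degrees between $2$ and $D$. We prove the Hardy--Littlewood formula for the prime solutions of $\F(\x)=\bs0$ when $n\ge D^32^{D+16}R^2$. The previous requirement was of order $D^24^DR^5$, while the theorem of Browning and Heath-Brown for integer solutions needs order $D^22^DR^2$. Singular and inhomogeneous systems are also covered. The main tool is a Weyl inequality over primes in many variables, with exponent of order $d^22^d$ in degree $d$. We also show that, for differing degrees, the underlying $L^1$ estimate can fail unless the rank is at least quadratic in $R$.
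\end{abstract}
\maketitle

\section{Introduction and statement of results}

The circle method counts the integer solutions of a system of equations in sufficiently many variables. A basic question is how many more variables it needs if the solutions are to be prime. Linear and diagonal equations were treated by Vinogradov \cite{Vin} and Hua \cite{Hua}, and non-diagonal quadratic forms by Liu \cite{Liu}, Zhao \cite{Zhao} and Green \cite{Gre}. This paper concerns general systems.

Let $\F=(F_1,\ldots,F_R)$ be a system of forms in $\Z[x_1,\ldots,x_n]$, each of degree at least $2$, and let $D$ be the largest degree. Let $V$ be the affine variety
\begin{equation}\label{F=0}
\F(\x)=\bs0,
\end{equation}
and let $V(\mathbb P)$ be the set of its points with prime coordinates. A solution is \emph{nonsingular} if the Jacobian matrix has rank $R$ there, and $\F$ is \emph{nonsingular} if all its nonzero complex solutions are. Following Bourgain, Gamburd and Sarnak \cite{BGS}, one expects $V(\mathbb P)$ to be Zariski dense in $V$ when $n$ is large and there is no local obstruction.

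For integer solutions and equal degrees, Birch \cite{Bir} needs a number of variables of order $D2^DR^2$. Rydin Myerson \cite{Mye} introduced a method giving bounds linear in $R$ in that setting. For differing degrees, Browning and Heath-Brown \cite{BHB} need order $D^22^DR^2$.

The first general results in primes, by Cook and Magyar \cite{CM} for equal degrees and Yamagishi \cite{Yam18} for differing degrees, had bounds of tower type. Bounds of size $4^D$ times a polynomial were found by Yamagishi \cite{Yam22} for one form and by Liu and Zhao \cite{LZ} for equal degrees. For nonsingular systems of differing degrees, Liu and Xie \cite{LX} proved the asymptotic formula when
\begin{equation}\label{old}
n\ge D^24^{D+6}R^5,
\end{equation}
and in \cite{LX2} they relaxed this to $n\ge D^24^{D+2}R^5$. Recently Diao and Yamagishi \cite{DY} showed that $n\ge24D^42^D$ suffices for one nonsingular form of degree $D\ge4$, and raised the question of an extension to systems.

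We replace $4^D$ by $2^D$ for all systems, and at the same time $R^5$ by $R^2$.

\begin{theorem}\label{Thm1}
Let $\F$ be a nonsingular system of $R$ forms with degrees between $2$ and $D$, and let
\begin{equation}\label{new}
n\ge D^32^{D+16}R^2.
\end{equation}
Suppose that \eqref{F=0} has

{\rm(i)} a nonsingular solution in $(\Z_p^\times)^n$ for every prime $p$, and

{\rm(ii)} a nonsingular solution in $(0,1)^n$.

\noindent Then $V(\mathbb P)$ is Zariski dense in $V$.
\end{theorem}

Thus primes need only $O(D)$ times as many variables as the integer bound quoted from \cite{BHB}. If the degrees differ then $D\ge3$ and $R\ge2$, and \eqref{new} is always smaller than \eqref{old}. It is smaller than the bound of \cite{LX2} when $2^DR^3>2^{12}D$, that is, for all but finitely many pairs $(D,R)$.

The quantitative version requires neither homogeneity nor nonsingularity. Let $\F$ now be any system of $R$ integral polynomials with degrees between $2$ and $D$. Let $\Delta$ be the set of degrees that occur. For $d\in\Delta$, let $\F_d=(F_{1,d},\ldots,F_{r_d,d})$ consist of the members of degree $d$, and let $\F_d^*$ consist of their leading forms. Put
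\[
\cD=\sum_{d}dr_d,\qquad \cR=R+\sum_{d<e}r_dr_e\le\frac{R(R+1)}2 .
\]
Define the \emph{rank} of $\F$ by
\[
\varrho=\min_{d\in\Delta}\ \min_{\bs0\ne\ba\in\mathbb C^{r_d}}
\operatorname{codim}\{\x\in\mathbb C^n:\nabla(\ba\cdot\F^*_d)(\x)=\bs0\}.
\]
Fix a box $\mathfrak B=\prod_i(b_i',b_i'']$ with $0<b_i'<b_i''<1$. With $\Lambda(\x)=\prod_i\Lambda(x_i)$ and $\T=\R/\Z$, set
\[
N_\F(P)=\sum_{\substack{\x\in P\mathfrak B\\ \F(\x)=\bs0}}\Lambda(\x),\qquad
S_\F(\al)=\sum_{\x\in P\mathfrak B}\Lambda(\x)e(\al\cdot\F(\x))\quad(\al\in\T^R).
\]

\begin{theorem}\label{Thm2}
Suppose that $\varrho\ge D^32^{D+16}\cR$. Then for every $A>0$,
\[
N_\F(P)=\mathfrak S_\F\mathfrak I_\F P^{n-\cD}+O\big(P^{n-\cD}(\log P)^{-A}\big),
\]
where the singular series $\mathfrak S_\F$ and singular integral $\mathfrak I_\F$, defined in \S\ref{major}, converge absolutely. Moreover
\begin{equation}\label{L1}
\int_{\T^R}|S_\F(\al)|\,d\al\ll P^{n-\cD}.
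\end{equation}
The main term is positive if {\rm(i)} holds and the leading forms have a nonsingular common zero in the interior of $\mathfrak B$.
\end{theorem}

The quantity $\cR$ is linear in $R$ when all but boundedly many of the polynomials have the same degree. One might hope to replace $\cR$ by $R$ in general. For \eqref{L1} this is impossible.

\begin{theorem}\label{Thm3}
Let $r,s\ge100$. There is a system of $r$ quartic and $s$ quadratic forms with $\varrho\ge rs/100$ such that, for $\mathfrak B=(\frac14,\frac12]^n$ and arbitrarily large $P$,
\[
\int_{\T^R}|S_\F(\al)|\,d\al\ge P^{n-\cD+1}.
\]
\end{theorem}

Here $\cR=rs+r+s$. So the order $\cR$ in Theorem \ref{Thm2} cannot be lowered by any argument that bounds $S_\F$ in absolute value on the minor arcs. Theorem \ref{Thm3} does not rule out a better bound for the asymptotic formula alone, and we do not claim that the dependence on $D$ is best possible.

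\section{Outline of the proof of Theorem \ref{Thm2}}

We have $N_\F(P)=\int_{\T^R}S_\F(\al)\,d\al$. Let $\mathfrak M(Q)$ be the set of $\al$ with
\begin{equation}\label{arcs}
\alpha_{i,d}=\frac{a_{i,d}}q+\frac{\theta_{i,d}}{P^d},\qquad
q\le Q,\quad (q,\ba)=1,\quad |\theta_{i,d}|\le Q,
\end{equation}
and let $\mathfrak m(Q)$ be its complement. Our minor arc estimates lose only powers of $\log P$. Hence $Q$ can be a power of $\log P$, and the Siegel--Walfisz theorem suffices on the major arcs.

As in \cite{Yam22,LX}, we apply Vaughan's identity to every variable, writing $x_i=u_iv_i$. A phase of degree $d$ then has degree $d$ in both $\bu$ and $\bv$, and differencing in both leads to $4^d$. We difference only in $\bu$. For a diagonal form this is enough, since what remains is a product of problems in one variable.

The new ingredient is a reduction to that case. The weight $\Lambda(\x)$ is a product of functions of single coordinates. Proposition \ref{struct} shows that a symmetric multilinear form which correlates with any such product agrees with a diagonal form modulo $1$, approximately and on a dense set. This gives the Weyl inequality in Proposition \ref{Weyl}.

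We then descend through the degrees, as in \cite{BHB}. The denominators produced by the higher degrees turn out to have only small prime factors, so they can be shared among the $d$ differencing steps. Differencing along factors of the modulus is familiar from Heath-Brown \cite{HB} and Diao and Wurzinger \cite{DW}.

\medskip\noindent\emph{Notation.}
Throughout, $P$ is large and $\cL=\log P$. We write $X\lesssim Y$ for $X\ll Y\cL^{O(1)}$. Implied constants, including this power of $\cL$, may depend on $n$, $D$, $\mathfrak B$ and $\F$. Juxtaposed vectors are multiplied coordinatewise. We put $[H]=\Z\cap[-H,H]$ and $I^c=\{1,\ldots,n\}\setminus I$. The symbols $\Pr$ and $\E$ refer to independent uniform choices from the stated ranges. For a $d$-linear form $T$ on $\R^n$ we write
\[
T_i(\h_1,\ldots,\h_{d-1})=T(\h_1,\ldots,\h_{d-1},\bs e_i).
\]

\section{Multilinear conditions and differencing}

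Let $\h_1,\ldots,\h_k$ range over boxes $B_j=\prod_i[H_{ji}]$, and write $CB_j=\prod_i[CH_{ji}]$. A \emph{multilinear condition} $E$ is a system of $O(1)$ inequalities
\[
\|\phi_\iota(\h_1,\ldots,\h_k)\|\le\eps_\iota,
\]
where the $\phi_\iota$ are real $k$-linear forms. Over finite fields, analogues of the following facts are due to Lovett \cite{Lov}.

\begin{lemma}\label{calc}
Let $C\ge1$ be fixed. The following hold uniformly in the forms, the boxes and the $\eps_\iota$.

{\rm(i)} For any real $b_\iota$ we have $\Pr(\|\phi_\iota-b_\iota\|\le C\eps_\iota\text{ for all }\iota)\ll\Pr(E)$.

{\rm(ii)} Let $A_j$ be integer matrices and $B_j'$ boxes with $A_jB'_j\subseteq CB_j$. For $\h_j\in B_j'$, the tuple $(A_1\h_1,\ldots,A_k\h_k)$ satisfies $E$ with probability $\gg\Pr(E)$.

{\rm(iii)} Any two multilinear conditions on the same boxes satisfy $\Pr(E\cap E')\gg\Pr(E)\Pr(E')$.
\end{lemma}

\begin{proof}
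Consider a system
\[
\|\phi_\iota(A_1\h_1+\ba_{\iota1},\ldots,A_k\h_k+\ba_{\iota k})-b_\iota\|\le C\eps_\iota .
\]
Fix $\h_2,\ldots,\h_k$. Divide the solutions $\h_1$ into $O(1)$ classes, so that each class lies in one orthant and on it the $\iota$-th expression stays in an arc of length $\eps_\iota$. Subtract one member of the largest class from all its members. The differences lie in the box, and solve the system with $\ba_{\iota1}$, $b_\iota$ and $C$ removed. Now repeat this with $\h_2,\ldots,\h_k$. We conclude that removing all the shifts, and the factor $C$, reduces the probability by at most a constant factor. This proves (i).

For (ii), choose $\ba_j\in(C+1)B_j$ at random. For fixed $\h_j$, the vector $A_j\h_j+\ba_j$ takes each value in $B_j$ with probability $\gg1/|B_j|$. So for some choice of the $\ba_j$ the shifted tuple satisfies $E$ with probability $\gg\Pr(E)$, and we remove the shifts. For (iii), the same averaging gives a shift $\ba$ such that $E(\h)$ and $E'(\h+\ba)$ both hold with probability $\gg\Pr(E)\Pr(E')$. Again we remove the shift.
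\end{proof}

Dividing $\T$ into arcs of length about $1/H_\iota$ and using (i), we find for $1\le H_\iota\le P$ that
\begin{equation}\label{min}
\E\prod_\iota\min\Big(1,\frac1{H_\iota\|\phi_\iota-b_\iota\|}\Big)
\lesssim\Pr\big(\|\phi_\iota\|\le H_\iota^{-1}\text{ for all }\iota\big).
\end{equation}
In place of Davenport's shrinking lemma we use the following remark. If $t$ is a positive integer and $t\eps<\frac12$, then
\begin{equation}\label{digits}
\|t^a\theta\|\le\eps\quad(0\le a\le k)\qquad\Longrightarrow\qquad\|\theta\|\le\eps t^{-k},
\end{equation}
because $\|t^{a+1}\theta\|=t\|t^a\theta\|$ for each $a<k$.

We next describe the phases to be studied. Let $2\le d\le D$ and $1\le M\le P^{1/4}$, and let $m=m_1\cdots m_d$ with positive integers $m_j\le M$. Suppose that
\begin{equation}\label{phase}
f(\x)=f_0(\x)+\frac{G(\x)}m+\frac{M^d}mf_1\Big(\frac\x P\Big).
\end{equation}
Here $f_0$ is any real polynomial of degree at most $d$, $G$ is any integral polynomial, and $f_1$ is a real polynomial of degree at most $D$ with coefficients $O(1)$. With $\partial_\h f(\x)=f(\x+\h)-f(\x)$, define the symmetric $d$-linear form
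\begin{equation}\label{defT}
T(\h_1,\ldots,\h_d)=m\,\partial_{\h_1}\cdots\partial_{\h_d}f_0 .
\end{equation}

\begin{lemma}\label{diff}
Let $M\le U_i\le P$. Let $\bv,\bv',\bs c\in\Z^n$ satisfy $|v_i|,|v_i'|\le2P/U_i$ and $|c_i|\le2P$. Let $g_i$ be supported on $[1,U_i]$ with $|g_i|\le1$, and put
\[
\Sigma=\frac1{U_1\cdots U_n}\sum_\bu\prod_ig_i(u_i)\,e\big(f(\bv\bu)-f(\bv'\bu+\bs c)\big).
\]
Let $\bk_1,\ldots,\bk_d$ range over $\prod_i[U_i/M]$. Then there are functions $\psi_i$ with $|\psi_i|\le1$ such that
\begin{equation}\label{diff1}
|\Sigma|^{2^d}\ll\Big|\E\prod_i\psi_i(k_{1i},\ldots,k_{di})\,e\big(X(\bk_1,\ldots,\bk_d)\big)\Big|,
\end{equation}
where $X=T(\bv\bk_1,\ldots,\bv\bk_d)-T(\bv'\bk_1,\ldots,\bv'\bk_d)$. If every $g_i$ has variation $O(1)$, then $|\Sigma|^{2^d}\lesssim p(\bv,\bv')$, where $p(\bv,\bv')$ is the probability that for all $i$
\begin{equation}\label{diff2}
\|v_iT_i(\bv\bk_1,\ldots,\bv\bk_{d-1})-v_i'T_i(\bv'\bk_1,\ldots,\bv'\bk_{d-1})\|\le M/U_i.
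\end{equation}
\end{lemma}

\begin{proof}
Apply van der Corput's inequality $d$ times, with shifts $m_j\bk_j$, keeping the Fej\'er weights. These weights and the differenced $g_i$ factor over the coordinates $i$. The differenced phase has three parts. The part from $f_0$ is $X$. Every monomial of a $d$-th difference contains a coordinate of each of the $d$ shifts. Hence the part from $G/m$ is an integer. For the same reason the part from $f_1$ acquires the factor $\prod_j(m_j/M)=m/M^d$. It is therefore a polynomial $w$ with coefficients $O(1)$ in the variables $u_i/U_i$ and $Mk_{ji}/U_i$, which lie in $[-1,1]$.

Expand $e(w)$ as a power series in these variables. Its coefficients have absolute sum $O(1)$, and each monomial factors over $i$. Choosing a suitable monomial and summing over $\bu$ gives \eqref{diff1}. If $g_i$ has variation $O(1)$, then so does $\psi_i$ as a function of $k_{di}$. Partial summation over $\bk_d$ and \eqref{min} give the last assertion.
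\end{proof}

\section{A structure proposition}

Throughout this section $Z\ge5$, $Z^2\le H\le P$, $0<\delta\le1$, and the functions $\psi_i$ are bounded by $1$. We begin with matrices. The next lemma may be compared with the exact structure theory for matrices of small off-diagonal rank in Zhao \cite{Zhao}.

\begin{lemma}\label{matrix}
Let $A$ be a real symmetric $n\times n$ matrix such that
\[
\Big|\E_{\x,\z\in[H]^n}\prod_i\psi_i(x_i,z_i)\,e(\z\cdot A\x)\Big|\ge\delta .
\]
Then there are a set $I$ with $Z^{|I^c|}\lesssim\delta^{-8}$ and real numbers $\gamma_i$ such that
\[
\Pr_{\x\in[H/Z]^n}\big(\|(A\x)_i-\gamma_ix_i\|\le Z/H\text{ for all }i\in I\big)\gtrsim\delta^{12}.
\]
\end{lemma}

\begin{proof}
For $J\subseteq\{1,\ldots,n\}$, let $E_J(X,\eps)$ be the set of $\x\in[X]^n$ supported on $J$ such that $\|(A\x)_i\|\le\eps$ for all $i\notin J$. Its density is taken relative to $[X]^J$.

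Fix suitable values of $x_i$ $(i\notin J)$ and $z_i$ $(i\in J)$. We obtain $|\E\,a(\x)b(\z)e(\z\cdot A\x)|\ge\delta$, where now $\x$ is supported on $J$, $\z$ is supported on $J^c$, and $|a|,|b|\le1$. Cauchy's inequality in $\z$ and \eqref{min} show that
\begin{equation}\label{cut}
E_J(H,1/H)\text{ has density }\gtrsim\delta^2\quad\text{for every }J.
\end{equation}
Let $t=\lfloor H/Z\rfloor$. By Lemma \ref{calc}(ii) and (iii), a proportion $\gtrsim\delta^4$ of the $\y\in[Z/2]^J$ have both $\y$ and $t\y$ in $E_J(H,1/H)$. By \eqref{digits}, the set $Y_J=E_J(Z/2,2Z/H^2)$ therefore has $\gtrsim\delta^4Z^{|J|}$ elements.

For $i\in J$, let $q_i(J)$ be the least positive value of $y_i$ for $\y\in E_J(Z,4Z/H^2)$, and put $q_i(J)=2Z$ if there is none. Distinct $i$-th coordinates of elements of $Y_J$ differ by at least $q_i(J)$. Hence $|Y_J|\le\prod_{i\in J}3Z/q_i(J)$, and so
\[
\prod_{i\in J}q_i(J)\lesssim\delta^{-4}\quad\text{for every }J.
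\]

Now choose $J$ uniformly at random. Put $q_i=q_i(J^c\cup\{i\})$ for $i\in J$, and $q_i=q_i(J\cup\{i\})$ for $i\notin J$. For each $i$, the set appearing here is uniformly distributed among the sets containing $i$. Therefore
\[
\E\sum_{i=1}^n\log q_i=2\,\E\sum_{i\in J}\log q_i(J),
\]
and we may fix $J$ with $q_1\cdots q_n\lesssim\delta^{-8}$. The set $I=\{i:q_i\le Z\}$ then satisfies $Z^{|I^c|}\lesssim\delta^{-8}$.

Consider the vectors $\x=\x'+\x''$ with $\x'\in E_J(H/Z,1/H)$ and $\x''\in E_{J^c}(H/Z,1/H)$. By \eqref{cut} and Lemma \ref{calc}(ii), they have density $\gtrsim\delta^4$ in $[H/Z]^n$. For $i\in I\cap J$, fix $\y\in E_{J^c\cup\{i\}}(Z,4Z/H^2)$ with $y_i=q_i$, and put $\gamma_i=(A\y)_i/q_i$. Modulo $1$ we have
\[
\y\cdot A\x'\equiv q_i(A\x')_i+O(Z/H),\qquad
\x'\cdot A\y\equiv q_i\gamma_ix_i+O(1/H).
\]
The two left sides are equal, since $A$ is symmetric. Also $\|q_i(A\x'')_i\|\le Z/H$. Hence
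\[
\|q_i((A\x)_i-\gamma_ix_i)\|\ll Z/H .
\]
Exchanging $J$ and $J^c$, we define $\gamma_i$ and obtain the same bound for $i\in I\setminus J$. Thus for each $i\in I$, the number $(A\x)_i-\gamma_ix_i$ is within $O(Z/H)$ of one of $q_i$ points of $\T$. Take the most popular choice of these points, at a cost $\prod_{i\in I}q_i\lesssim\delta^{-8}$, and apply Lemma \ref{calc}(i).
\end{proof}

\begin{proposition}\label{struct}
Let $T$ be a real symmetric $d$-linear form such that
\[
\Big|\E_{\bk_1,\ldots,\bk_d\in[H]^n}\prod_i\psi_i(k_{1i},\ldots,k_{di})\,e(T(\bk_1,\ldots,\bk_d))\Big|\ge\delta .
\]
Then there is a set $I$ with $Z^{|I^c|}\lesssim\delta^{-8}$ and the following property. For any $\bl_1,\ldots,\bl_{d-1}\in[H/Z^2]^n$, a proportion $\gtrsim\delta^{19d^2}$ of the tuples $\y_1,\ldots,\y_{d-1}\in[Z]^n$ satisfy, for all $i\in I$,
\begin{equation}\label{diag}
\big\|T_i(\bl_1\y_1,\ldots,\bl_{d-1}\y_{d-1})
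-\ell_{1i}\cdots\ell_{d-1,i}\,T_i(\y_1,\ldots,\y_{d-1})\big\|\le\frac{2dZ}H .
\end{equation}
\end{proposition}

\begin{proof}
For a proportion at least $\delta/2$ of the tuples $\h=(\bk_2,\ldots,\bk_{d-1})$, the matrix $A$ of $T(\cdot,\h,\cdot)$ satisfies the hypothesis of Lemma \ref{matrix} with $\delta/2$. (When $d=2$ there is just the empty tuple.) For a proportion $\gg\delta$, the resulting set $I$ is the same. Fix such an $\h$, and put $A'=A-\operatorname{diag}(\gamma_i)$, with $\gamma_i=0$ for $i\notin I$.

Let $t=\lfloor H/Z^2\rfloor$ and $\bl\in[t]^n$. By Lemma \ref{calc}(ii) and (iii), for a proportion $\gtrsim\delta^{36}$ of the $\y\in[Z]^n$, all three vectors $\x=\y,\ t\y,\ \bl\y$ satisfy $\|(A'\x)_i\|\le Z/H$ for $i\in I$. For these $\y$, \eqref{digits} gives $\|\ell_i(A'\y)_i\|\le Z/H$. Define
\[
W_i(\bl;\y,\h)=T_i(\bl\y,\h)-\ell_iT_i(\y,\h).
\]
The diagonal terms cancel, so $W_i=(A'(\bl\y))_i-\ell_i(A'\y)_i$. Letting $\h$ vary again, we have shown that for every $\bl\in[t]^n$,
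\begin{equation}\label{comm}
\Pr_{\y,\h}\big(\|W_i(\bl;\y,\h)\|\le2Z/H\text{ for all }i\in I\big)\gtrsim\delta^{37}.
\end{equation}
This is a multilinear condition in $\y,\bk_2,\ldots,\bk_{d-1}$.

By the symmetry of $T$, the difference in \eqref{diag} telescopes to $\sum_{j=1}^{d-1}\ell_{1i}\cdots\ell_{j-1,i}W_i^{(j)}$, where
\[
W_i^{(j)}=W_i\big(\bl_j;\y_j,(\y_1,\ldots,\y_{j-1},\bl_{j+1}\y_{j+1},\ldots,\bl_{d-1}\y_{d-1})\big).
\]
For $0\le a<j$, multiplying $\y_1,\ldots,\y_a$ by $t$ turns $W_i^{(j)}$ into $t^aW_i^{(j)}$, and keeps all the arguments in their boxes. So by \eqref{comm} and Lemma \ref{calc}(ii), the condition
\[
\|t^aW_i^{(j)}\|\le2Z/H\qquad(i\in I)
\]
has probability $\gtrsim\delta^{37}$. There are $d(d-1)/2$ pairs $(a,j)$. By Lemma \ref{calc}(iii), all these conditions hold together with probability $\gtrsim\delta^{19d^2}$. When they do, \eqref{digits} gives $\|W_i^{(j)}\|\le2Z/(Ht^{j-1})$, and \eqref{diag} follows.
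\end{proof}

\section{Sums over primes}

For a real $d$-linear form $T$, and $\y_1,\ldots,\y_{d-1}$ ranging over $[Z]^n$, put
\[
\cB(T;Z,\eps)=\max_IZ^{-|I^c|}\Pr\big(\|T_i(\y_1,\ldots,\y_{d-1})\|\le\eps\text{ for all }i\in I\big).
\]
The term $I=\{1,\ldots,n\}$ is the quantity that occurs in Birch's form of Weyl's inequality.

\begin{proposition}\label{Weyl}
Let $f$ and $T$ be as in \eqref{phase} and \eqref{defT}, and let $5\le Z\le P^{1/25}$. Then
\[
\Big|P^{-n}\sum_{\x\in P\mathfrak B}\Lambda(\x)e(f(\x))\Big|^{2^{d+10}d^2}
\lesssim\cB\big(T;Z,(MZ^2/P)^d\big).
\]
\end{proposition}

We first treat the problem in one variable to which this will be reduced. In this section $s=2^{d-1}$, so that $d\le s$ and $2d^2\le5s$.

\begin{lemma}\label{one}
Let $P^{1/6}\le L\le P$ and $P^{-1/75}\le\eta\le1$, and let $V$ be a positive integer. Let $v$ be a uniform integer in $[V,2V)$. Suppose that either $v'=0$, or $V\ge P^{1/5}$ and $v'$ is an independent copy of $v$. For $\gamma\in\R$ put
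\[
\pi(v,v')=\Pr_{\ell_1,\ldots,\ell_{d-1}\in[L]}\big(\|(v^d-v'^d)\ell_1\cdots\ell_{d-1}\gamma\|\le1/L\big).
\]
If $\E\,\pi(v,v')^{1/s}\ge\eta^{1/s}$, then there is a fraction $a/q$ with
\[
q\lesssim\eta^{-9},\qquad|\gamma-a/q|\lesssim\eta^{-3}(LV)^{-d}.
\]
\end{lemma}

\begin{proof}
Put $\sigma=\frac12\eta^{1/s}$. We can fix $v'$ and a set $\mathcal V$ of at least $\sigma V$ values of $v$ with $\pi(v,v')\ge\sigma^s\gg\eta$.

Let $v\in\mathcal V$ and $\theta=(v^d-v'^d)\gamma$, and write $X=L^{d-1}$. Tuples with some $\ell_j=0$ contribute only $O(1/L)$ to $\pi(v,v')$. By Cauchy's inequality and $\sum_{k\le X}\tau_{d-1}(k)^2\lesssim X$, at least $\xi X$ integers $k\in[1,X]$ satisfy $\|k\theta\|\le1/L$, where $\xi\gtrsim\eta^2$. Two of them differ by some $q_v\le2/\xi$, so $\beta=\|q_v\theta\|\le2/L$. If $\beta\ne0$, counting in each residue class modulo $q_v$ gives
\[
\xi X\le q_v\Big(\frac{\beta X}{q_v}+2\Big)\frac4{L\beta}=\frac{4X}L+\frac{8q_v}{L\beta}.
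\]
Since $\xi\ge8/L$, we get $\beta\le16q_v/(\xi L^d)$ in all cases. So, with $Q=16/\xi\lesssim\eta^{-2}$,
\begin{equation}\label{qv}
q_v\le Q,\qquad|(v^d-v'^d)\gamma-a_v/q_v|\le QL^{-d}\qquad(v\in\mathcal V)
\end{equation}
for some integers $a_v$.

Let $K=\lceil4d/\sigma\rceil$, so that $K^d\ll\eta^{-1}$ and $K^{2d^2}\ll\eta^{-5}$. If $V<K$, then we are in the case $v'=0$, and the lemma follows on dividing \eqref{qv} by $v^d$. So suppose that $V\ge K$.

For each positive integer $t\le V/K$, the range of $v$ is covered by at most $2V/K$ progressions of length $K$ and difference $t$. One of them contains $2d$ elements of $\mathcal V$. For any $d+1$ of these, say $v_j=w+tk_j$ with $0\le k_j<K$, Lagrange's formula gives
\begin{equation}\label{Lag}
t^d=\sum_j\frac{v_j^d-v'^d}{\prod_{i\ne j}(k_j-k_i)}.
\end{equation}
By \eqref{qv}, $t^d\gamma$ is therefore within $\eps=(d+1)QL^{-d}$ of a fraction $b_t$ with denominator at most $Q_1=Q^{d+1}K^{d^2}$. Our hypotheses give
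\begin{equation}\label{small}
\eps K^dQ_1^2\lesssim(\eta^{-10}/L)^d\le P^{-d/30}.
\end{equation}
If $2t\le V/K$, then $|b_{2t}-2^db_t|\ll\eps$, and \eqref{small} forces $b_{2t}=2^db_t$. Write $b_1=a/q$ in lowest terms, and take for $t$ the largest power of $2$ not exceeding $V/K$. We obtain
\[
|\gamma-a/q|\ll\eps K^dV^{-d}\lesssim\eta^{-3}(LV)^{-d}.
\]

It remains to bound $q$. For $v\in\mathcal V$, the fractions $(v^d-v'^d)a/q$ and $a_v/q_v$ differ by $O(\eps K^d)$, so they are equal by \eqref{small}. Thus $q\mid q_v(v^d-v'^d)$. Take the $2d$ elements $v_j$ found for $t=1$, and put $c=\prod_{i<j}|v_i-v_j|\le K^{2d^2}$. By \eqref{Lag}, $c$ is an integral combination of any $d+1$ of the numbers $v_j^d-v'^d$. Hence $q'=q/(q,c)$ divides the least common multiple of any $d+1$ of the $q_{v_j}$. Each prime power dividing $q'$ must then divide at least $d$ of the $2d$ numbers $q_{v_j}$. So $q'^d\le Q^{2d}$, and $q\le cQ^2\lesssim\eta^{-9}$.
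\end{proof}

\begin{proof}[Proof of Proposition \ref{Weyl}]
Let the sum have absolute value $\lambda P^n$, where we may assume $0<\lambda\le1$. Put $\delta=\lambda^{2^d}$ and $H=P/M$.

\emph{Step 1: the diagonal model.} Apply \eqref{diff1} with $U_i=P$, $v_i=1$, $\bv'=\bs c=\bs0$, and with $g_i$ equal to $\Lambda/\cL$ on the $i$-th side of $P\mathfrak B$. It shows that the hypothesis of Proposition \ref{struct} holds with a lower bound $\gtrsim\delta$. We average the conclusion over the $\bl_j$. This gives a set $I$ with $Z^{|I^c|}\lesssim\delta^{-8}$, and a set $\mathcal Y$ of tuples $\y=(\y_1,\ldots,\y_{d-1})$ of density $\gtrsim\delta^{19d^2}$. For each $\y\in\mathcal Y$, condition \eqref{diag} holds for a proportion $\gtrsim\delta^{19d^2}$ of the tuples $(\bl_j)$.

\emph{Step 2: Vaughan's identity.} Apply Vaughan's identity \cite[\S13.4]{IK} to each $\Lambda(x_i)$, with both parameters $P^{1/4}$. In the bilinear part call the smaller variable $v$, and split all ranges of $v$ dyadically. On the $i$-th side of $P\mathfrak B$, this writes $\Lambda(x)/\cL$ as a sum of $O(\cL)$ functions
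\[
\sum_{uv=x,\ V\le v<2V}a(u)b(v)g_v(u).
\]
Here $V\le P^{1/2}$ and $|a|,|b|\le\tau$. The function $g_v$, which includes the cutoff, is bounded by $1$, has variation $O(1)$, and is supported on $[1,U]$ with $U=P/V$. Either $a=1$ (type I) or $V\ge P^{1/5}$ (type II). Choose one such function for each $i$, so that the resulting sum is $\gtrsim\lambda P^n$ in absolute value.

Apply Cauchy's inequality, keeping outside the variables $v_i$ of type I and $u_i$ of type II. The other variables acquire copies $u'_i$ (type I) and $v'_i$ (type II). Put $v_i'=0$ and $c_i=v_iu'_i$ for type I, and $c_i=0$ for type II. For fixed $\bv,\bv'$ and $\bs c$, the sum over $\bu$ is then a sum $\Sigma$ as in Lemma \ref{diff}, with weights of variation $O(1)$. A second use of Cauchy's inequality removes the remaining divisor weights and gives $\lambda^4\lesssim\E|\Sigma|^2$. By Lemma \ref{diff},
\begin{equation}\label{TypeII}
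\E\,p(\bv,\bv')^{1/s}\gtrsim\lambda^4=\delta^{2/s}.
\end{equation}

\emph{Step 3: separating the coordinates.} Fix $\y\in\mathcal Y$. Put $\gamma_i=T_i(\y_1,\ldots,\y_{d-1})$ and $L_i=U_i/(MZ^2)\ge P^{1/6}$. Let $\bl_1,\ldots,\bl_{d-1}$ range over $\prod_i[L_i]$. For fixed $\bv,\bv'$, consider three multilinear conditions on the $\bl_j$:
\begin{itemize}
\item \eqref{diff2} with $\bk_j=\bl_j\y_j$;
\item \eqref{diag} with $\bv\bl_j$ in place of $\bl_j$;
\item \eqref{diag} with $\bv'\bl_j$ in place of $\bl_j$.
\end{itemize}
Since $ZL_i\le U_i/M$ and $V_iL_i=H/Z^2$, Lemma \ref{calc}(ii) applies to each. By Lemma \ref{calc}(iii), they hold together with probability $\gtrsim\delta^{38d^2}p(\bv,\bv')$. Together they imply
\[
\|(v_i^d-v_i'^d)\ell_{1i}\cdots\ell_{d-1,i}\gamma_i\|\ll\frac M{U_i}+\frac{V_iZ}H\ll\frac1{L_i}\qquad(i\in I).
\]
These events are independent for different $i$. Let $\pi_i$ be defined as in Lemma \ref{one}, with $\gamma_i,L_i,V_i$. By Lemma \ref{calc}(i),
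\[
\prod_{i\in I}\pi_i(v_i,v_i')\gtrsim\delta^{38d^2}p(\bv,\bv').
\]
Take $s$-th roots, average over $\bv,\bv'$, and use \eqref{TypeII}. The numbers $\eta_i=(\E\,\pi_i^{1/s})^s\le1$ then satisfy
\begin{equation}\label{eta}
\prod_{i\in I}\eta_i\gtrsim\delta^{39d^2}.
\end{equation}

\emph{Step 4: varying $\y$.} Let $I'=\{i\in I:\eta_i\ge Z^{-1/3}\}$. By \eqref{eta}, $Z^{|I\setminus I'|}\lesssim\delta^{-117d^2}$, and hence $Z^{n-|I'|}\lesssim\delta^{-119d^2}$. Pass to a subset of $\mathcal Y$, of relative density $\gtrsim1$, on which $I'$ and the dyadic sizes of the $\eta_i$ $(i\in I')$ are constant. On this subset, Lemma \ref{one} places each $\gamma_i$ with $i\in I'$ in a fixed union of $\lesssim\eta_i^{-21}$ arcs of $\T$, each of length
\[
(L_iV_i)^{-d}=(MZ^2/P)^d.
\]
Choose the most popular tuple of arcs. By \eqref{eta} and Lemma \ref{calc}(i),
\[
\Pr_\y\big(\|T_i(\y)\|\le(MZ^2/P)^d\text{ for all }i\in I'\big)\gtrsim\delta^{(19+21\cdot39)d^2}=\delta^{838d^2}.
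\]
Since $838+119<2^{10}$, the proposition follows.
\end{proof}

\section{Contribution from the minor arcs}\label{minor}

With a view to removing prime powers later, we work here a little more generally. The leading forms are fixed and satisfy
\begin{equation}\label{rank}
\varrho\ge D^32^{D+16}\cR-2 .
\end{equation}
The coefficients of degree $k<d$ in $\F_d$ may be any integers of size $O(P^{d-k})$. Let $Z_0$ be a large constant and $Z\ge Z_0$.

Fix $d\in\Delta$ and write $r=r_d$. Let $\Gamma=\partial_{\h_1}\cdots\partial_{\h_d}\F_d$, a vector of $r$ integral $d$-linear forms, and write $\Gamma_i(\y)=\Gamma(\y_1,\ldots,\y_{d-1},\bs e_i)$.

\begin{lemma}\label{geom}
Let $p>2Z$ be prime, and let $\ba\in\Z^r$ be nonzero modulo $p$. Then for every $I$, with $\y_j\in[Z]^n$,
\[
Z^{-|I^c|}\Pr\big(p\mid\ba\cdot\Gamma_i(\y)\text{ for all }i\in I\big)\ll Z^{-\varrho}.
\]
\end{lemma}

\begin{proof}
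That the rank is at least $\varrho$ is a first-order statement about algebraically closed fields. So it remains true over $\overline{\mathbb F}_p$ if $Z_0$ is large. On the diagonal $\y_1=\cdots=\y_{d-1}$, the equations $\ba\cdot\Gamma_i=0$ $(1\le i\le n)$ become $\nabla(\ba\cdot\F_d^*)=\bs0$. All the equations are homogeneous. Hence they define a variety of codimension at least $\varrho$, and those with $i\in I$ define one of codimension at least $\varrho-|I^c|$. Finally $[Z]$ embeds in $\mathbb F_p$, and by B\'ezout's theorem a variety of dimension $k$ and bounded degree has $O(Z^k)$ points with coordinates in $[Z]$.
\end{proof}

Define
\[
\mathcal E_d(\eps)=\{\bt\in\T^r:\cB(\bt\cdot\Gamma;Z,\eps)\ge Z^{-2\varrho/5}\}.
\]
Part (i) below is a form of Rydin Myerson's repulsion principle \cite{Mye}. Part (ii) refines the argument of Birch \cite[\S2]{Bir}.

\begin{lemma}\label{Ed}
{\rm(i)} If $0<\eps\le1/(20Z)$, then $\mathcal E_d(\eps)$ has measure $O(\eps^r)$.

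{\rm(ii)} If $\eps\le Z^{-dr}$ and $\bt\in\mathcal E_d(\eps)$, then there is a positive integer $q\le Z^{dr}$, with no prime factor exceeding $2Z$, such that $\|q\theta_k\|\le Z^{dr}\eps$ for $1\le k\le r$.
\end{lemma}

\begin{proof}
(i) Choose a prime $p$ between $1/(6\eps)$ and $1/(3\eps)$. Suppose that $\bt$ and $\bt+\ba/p$ both lie in $\mathcal E_d(\eps)$, with index sets $I$ and $I'$, where $\ba\not\equiv\bs0\bmod p$. If $\y$ satisfies both sets of inequalities, then for $i\in I\cap I'$ we have $\|\ba\cdot\Gamma_i(\y)/p\|\le2\eps<1/p$, so $p\mid\ba\cdot\Gamma_i(\y)$. Lemmas \ref{calc}(iii) and \ref{geom} now give $Z^{-4\varrho/5}\ll Z^{-\varrho}$, which is false. So the $p^r$ translates $\mathcal E_d(\eps)+\ba/p$ are disjoint.

(ii) Let $I$ attain the maximum in the definition of $\cB$. Let $\mathcal M$ be the set of vectors $\Gamma_i(\y)$, where $i\in I$ and $\y$ satisfies the corresponding inequalities. Each $\bs\mu\in\mathcal M$ has $|\bs\mu|\ll Z^{d-1}$ and $\|\bt\cdot\bs\mu\|\le\eps$. By Lemma \ref{geom}, $\mathcal M$ spans $\mathbb F_p^r$ for every prime $p>2Z$. In particular it contains $r$ linearly independent vectors. Cramer's rule gives $q$ and $\ba$ with
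\[
(q,\ba)=1,\qquad1\le q\ll Z^{(d-1)r},\qquad|q\bt-\ba|\ll Z^{(d-1)(r-1)}\eps .
\]
For $\bs\mu\in\mathcal M$, the integer $\ba\cdot\bs\mu$ is within $O(Z^{(d-1)r}\eps)=O(1/Z)$ of a multiple of $q$, so it is such a multiple. Thus $\mathcal M$ fails to span $\mathbb F_p^r$ for every $p\mid q$, and these primes are at most $2Z$.
\end{proof}

Put $\kappa=25D\cR+1$. Since $D\cR\ge2$, it follows from \eqref{rank} that
\begin{equation}\label{kappa}
2^{D+10}D^2\kappa\le2\varrho/5 .
\end{equation}

\begin{lemma}\label{large}
There is a constant $B\ge1$ such that, for $Z_0\le Z\le P^{1/25}$, the set
\[
\mathcal A(Z)=\{\al\in\T^R:|S_\F(\al)|\ge P^n\cL^BZ^{-\kappa}\}
\]
has measure $O(P^{-\cD}Z^{25D\cR})$. If also $Z^{5DR}\le P^{1/5}$, then $\mathcal A(Z)\subseteq\mathfrak M(Z^{5DR})$.
\end{lemma}

\begin{proof}
For $d\in\Delta\cup\{1\}$ put
\[
Q_d=Z^{5D\sum_{e>d}r_e},
\]
and call $d$ \emph{accessible} if $Q_d\le P^{d/5}$. Every degree above an accessible one is accessible. Let $\al\in\mathcal A(Z)$. We claim that for each accessible $d$ there is a positive integer $m$, with no prime factor exceeding $2Z$, such that
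\begin{equation}\label{desc}
m\le Q_d,\qquad\|m\alpha_{i,e}\|\le Q_dP^{-e}\qquad(e>d,\ 1\le i\le r_e).
\end{equation}
For the largest degree take $m=1$.

Suppose that the claim holds for an accessible $d\in\Delta$. Take the least such $m$, which depends only on the $\alpha_{i,e}$ with $e>d$. Distribute its prime factors one at a time among $m_1,\ldots,m_d$, always multiplying the smallest of these. This gives $m=m_1\cdots m_d$ with
\[
m_j\le M:=2ZQ_d^{1/d}\le P^{1/4}.
\]
By \eqref{desc}, the phase $\al\cdot\F$ has the shape \eqref{phase}, with $f_0=\sum_{e\le d}\al_e\cdot\F_e$ and $T=m\al_d\cdot\Gamma$. If $B$ is large enough, Proposition \ref{Weyl} and \eqref{kappa} give
\begin{equation}\label{inE}
m\al_d\in\mathcal E_d(\eps_d),\qquad\eps_d=(MZ^2/P)^d\le Z^{4D}Q_dP^{-d}.
\end{equation}
Let $d'$ be the next element of $\Delta\cup\{1\}$ below $d$, so that $Q_{d'}=Z^{5Dr_d}Q_d$. If $d'$ is accessible, then $Z^{dr_d}\eps_d\le Q_{d'}P^{-d}\le1$. Lemma \ref{Ed}(ii) then provides $q$ such that $mq$ satisfies \eqref{desc} for $d'$. This proves the claim. The case $d=1$ is the last assertion of the lemma.

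Now let $d\in\Delta$ and fix $\al_e$ for $e>d$. If $d$ is accessible, then \eqref{inE} and Lemma \ref{Ed}(i) confine $\al_d$ to a set of measure $O(\eps_d^{r_d})$, since multiplication by $m$ preserves measure. If $d$ is not accessible, then $1\le Q_d^5P^{-d}$. In either case $\al_d$ lies in a set of measure $\ll(Z^{4D}Q_d^5P^{-d})^{r_d}$. By Fubini's theorem, $\mathcal A(Z)$ has measure
\[
\ll P^{-\cD}Z^{4DR+25D\sum_{d<e}r_dr_e}\le P^{-\cD}Z^{25D\cR}.\qedhere
\]
\end{proof}

\begin{lemma}\label{minorarcs}
For $Z_0^{5DR}\le Q\le P^{1/5}$ we have
\[
\int_{\mathfrak m(Q)}|S_\F(\al)|\,d\al\ll P^{n-\cD}\cL^BQ^{-1/(5DR)}.
\]
Moreover $\int_{\T^R}|S_\F(\al)|\,d\al\lesssim P^{n-\cD}$.
\end{lemma}

\begin{proof}
Let $Z_1=Q^{1/(5DR)}$. By Lemma \ref{large}, $\mathfrak m(Q)$ does not meet $\mathcal A(Z_1)$. For $Z=2^jZ_1\le P^{1/25}$ with $j\ge1$, the set $\mathcal A(Z)\setminus\mathcal A(Z/2)$ contributes $O(P^{n-\cD}\cL^BZ^{-1})$. Outside the last of the sets $\mathcal A(Z)$ we have
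\[
|S_\F(\al)|\ll P^{n-\kappa/25}\cL^B\le P^{n-\cD-1/25}\cL^B,
\]
because $\cD\le D\cR$. Summing gives the first assertion. For the second take $Q=Z_0^{5DR}$, for which $\mathfrak M(Q)$ has measure $O(P^{-\cD})$.
\end{proof}

\section{Contribution from the major arcs and proofs of Theorems \ref{Thm1} and \ref{Thm2}}\label{major}

\subsection{The singular series and singular integral}
The system $\F$ is now fixed. Put
\[
C(q,\ba)=\frac1{\varphi(q)^n}\sum_{\h\in((\Z/q\Z)^\times)^n}e\Big(\frac{\ba\cdot\F(\h)}q\Big),\qquad
\upsilon(\bt)=\int_{\mathfrak B}e(\bt\cdot\F^*(\x))\,d\x,
\]
\[
\mathfrak S(Q)=\sum_{q\le Q}\ \sum_{\substack{\ba\bmod q\\(q,\ba)=1}}C(q,\ba),\qquad
\mathfrak I(Q)=\int_{[-Q,Q]^R}\upsilon(\bt)\,d\bt .
\]
We define $\mathfrak S_\F$ and $\mathfrak I_\F$ as the limits as $Q\to\infty$. Let $\mathfrak S^+(Q)$ and $\mathfrak I^+(Q)$ be the same expressions with $|C|$ and $|\upsilon|$, and put $\Pi(Q)=\mathfrak S^+(Q)\mathfrak I^+(Q)$.

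Let $Q$ be at most a fixed power of $\cL$. The arcs \eqref{arcs} are then disjoint. On them, the Siegel--Walfisz theorem and partial summation in each variable give
\[
S_\F(\al)=P^nC(q,\ba)\upsilon(\bt)+O(P^n\cL^{-A})
\]
for every $A$. Consequently, for every $A$,
\begin{align}
\int_{\mathfrak M(Q)}S_\F(\al)\,d\al&=P^{n-\cD}\big(\mathfrak S(Q)\mathfrak I(Q)+O(\cL^{-A})\big),\label{maj1}\\
\int_{\mathfrak M(Q)}|S_\F(\al)|\,d\al&=P^{n-\cD}\big(\Pi(Q)+O(\cL^{-A})\big).\label{maj2}
\end{align}

Given a large $Q$, choose $P$ so that $Q=\cL^{10DRB}$. Since $\mathfrak M(2Q)\setminus\mathfrak M(Q)\subseteq\mathfrak m(Q)$, Lemma \ref{minorarcs} and \eqref{maj2} give
\[
\Pi(2Q)-\Pi(Q)\ll Q^{-1/(10DR)}.
\]
This inequality does not involve $P$. Both factors of $\Pi$ are positive and nondecreasing. Summing dyadically, we see that $\mathfrak S_\F$ and $\mathfrak I_\F$ converge absolutely, and that
\begin{equation}\label{tail}
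\mathfrak S(Q)\mathfrak I(Q)=\mathfrak S_\F\mathfrak I_\F+O(Q^{-1/(10DR)}).
\end{equation}

\subsection{Proof of Theorem \ref{Thm2}}
Take $Q=\cL^{10DR(A+B)}$. The asymptotic formula follows from Lemma \ref{minorarcs}, \eqref{maj1} and \eqref{tail}. The bound \eqref{L1} follows from Lemma \ref{minorarcs} and \eqref{maj2}.

By absolute convergence and multiplicativity,
\[
\mathfrak S_\F=\prod_p\lim_{k\to\infty}\frac{p^{Rk}}{\varphi(p^k)^n}
\#\{\x\in((\Z/p^k\Z)^\times)^n:\F(\x)\equiv\bs0\bmod p^k\}.
\]
The product converges absolutely, and under (i) every factor is positive by Hensel's lemma. By absolute convergence and Fourier inversion,
\[
\mathfrak I_\F=\lim_{\eps\to0^+}\eps^{-R}\int_{\mathfrak B}\prod_{i,d}\max\Big(0,1-\frac{|F^*_{i,d}(\x)|}\eps\Big)d\x .
\]
By the implicit function theorem, this is positive if the leading forms have a nonsingular zero in the interior of $\mathfrak B$.\qed

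\subsection{Proof of Theorem \ref{Thm1}}
Let $\ba\ne\bs0$, and let $X$ be the cone on which $\nabla(\ba\cdot\F_d)$ vanishes. By Euler's identity $\ba\cdot\F_d=0$ on $X$, so $X\cap V$ is cut out of $X$ by $R-1$ forms. Nonsingularity gives $X\cap V=\{\bs0\}$, and hence $\dim X\le R-1$. Thus $\varrho\ge n-R+1$. Since $R^2-\cR\ge R(R-1)/2$, condition \eqref{new} implies the hypothesis of Theorem \ref{Thm2}.

Fixing one variable $x_j\le P$ gives a system whose leading forms are $\F|_{x_j=0}$. Its rank is at least $\varrho-2$, so \S\ref{minor} applies to it. By the second part of Lemma \ref{minorarcs}, each value of $x_j$ contributes $\lesssim P^{n-1-\cD}$ to $N_\F(P)$. So solutions involving a proper prime power contribute $\lesssim P^{n-\cD-1/2}$. It follows that $P\mathfrak B$ meets $V(\mathbb P)$ for all large $P$, whenever the interior of $\mathfrak B$ contains a real point of $V$.

The variety $V$ is irreducible, being the cone over a smooth complete intersection of positive dimension. By (ii), its real points in $(0,1)^n$ are therefore Zariski dense in it. Let $G$ be a polynomial that does not vanish identically on $V$, and let $G_k$ be its highest homogeneous part that does not. Choose a point of $V\cap(0,1)^n$ where $G_k\ne0$, and a small box $\mathfrak B$ around it. For large $P$ we have $|G|\gg P^k$ on $V\cap P\mathfrak B$. Hence $G$ does not vanish identically on $V(\mathbb P)$.\qed

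\section{Proof of Theorem \ref{Thm3}}

Let $N=\lfloor rs/40\rfloor$, $u=\lfloor r/8\rfloor$ and $a_i=i(N!)^2$ for $1\le i\le N$. In the $n=4N$ variables $w_i,x_i,y_i,z_i$ consider the forms
\begin{align*}
G_j&=\sum_ia_i^jz_i^2&&(0\le j<s),\\
F_k&=\sum_ia_i^kw_i(x_i^3-y_i^3)+\bs1_{k=2u-1}\sum_jG_j^2&&(0\le k<r).
\end{align*}
Here $\cD=4r+2s$. A nonzero combination of the $G_j$ involves more than $N-s$ of the $z_i$. On the singular locus of a nonzero combination of the $F_k$, we have $x_i^3=y_i^3$ for more than $N-r$ indices $i$. Hence $\varrho\ge N-\max(r,s)\ge rs/100$.

Let $X$ be a large integer, and put $P=X^u$ and $q_i=X-a_i$. The $a_i$ do not cover all classes modulo any $p^2$. By the usual sieve, all the $q_i$ are therefore squarefree for a set of $X$ of positive density. By the Bombieri--Vinogradov theorem, for almost all $X$ we also have
\[
\sum_{\substack{P/4<w\le P/2\\ w\equiv b\bmod q_i}}\Lambda(w)\gg\frac PX\qquad\text{for all $i$ and all $b$ with }(b,q_i)=1.
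\]
Fix a large $X$ with both properties. Sums weighted by $\Lambda$ will run over $(P/4,P/2]$.

Let $\al$ and $\bs\beta$ be the frequencies of the quartic and quadratic forms. Write $\theta_i=\sum_k\alpha_ka_i^k$ and $\gamma=\alpha_{2u-1}$. The exponential sum factors as $S'(\gamma,\bs\beta)\prod_iS_0(\theta_i)$, where
\begin{align*}
S_0(\theta)&=\sum_w\Lambda(w)\Big|\sum_x\Lambda(x)e(\theta wx^3)\Big|^2,\\
S'(\gamma,\bs\beta)&=\sum_\z\Lambda(\z)\,e\Big(\sum_j(\gamma G_j(\z)^2+\beta_jG_j(\z))\Big).
\end{align*}
Restrict $\al$ to the box $|\alpha_k-X^{-k-1}|\le P^{-4}X^{-3}$. There $\gamma\asymp P^{-2}$, and summing a geometric series gives $\theta_i=1/q_i+O(P^{-4}X^{-3})$.

Let $q=q_i$. Evaluating the Ramanujan sum, we have
\[
\sum_{\substack{b\bmod q\\(b,q)=1}}\sum_x\Lambda(x)e(bx^3/q)=\mu(q)\sum_x\Lambda(x)+O(q\cL^2),
\]
which is $\gg P$ in absolute value. By Cauchy's inequality and the choice of $X$, it follows that $S_0(1/q)\gg P^3X^{-2}$. Replacing $1/q$ by $\theta_i$ changes $S_0$ by $O(P^3X^{-3})$. So $S_0(\theta_i)\gg P^3X^{-2}$.

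Choose a constant $c$ with $|G_j(\z)|\le cP^2$ on the box, and put
\[
K(\bs\beta)=\prod_j\sum_{|t|\le cP^2}e(\gamma t^2+\beta_jt).
\]
Van der Corput's second derivative test gives $K(\bs\beta)\ll P^s$. By orthogonality, $\int S'\overline K\,d\bs\beta=\sum_\z\Lambda(\z)\gg P^N$. Hence $\int|S'|\,d\bs\beta\gg P^{N-s}$. Altogether,
\[
\int_{\T^R}|S_\F|\gg(P^{-4}X^{-3})^r(P^3X^{-2})^NP^{N-s}=P^{n-\cD}X^{us-3r-2N}.
\]
Finally $us-3r-2N\ge r(s/9-s/20-3)>u$, and the theorem follows.\qed

\begin{thebibliography}{99}

\bibitem{Bir} B.~J. Birch, Forms in many variables, Proc. Roy. Soc. Ser. A {\bf 265}, 245--263 (1961/62).

\bibitem{BGS} J. Bourgain, A. Gamburd, and P. Sarnak, Affine linear sieve, expanders, and sum-product, Invent. Math. {\bf 179}, 559--644 (2010).

\bibitem{BHB} T.~D. Browning and D.~R. Heath-Brown, Forms in many variables and differing degrees, J. Eur. Math. Soc. {\bf 19}, 357--394 (2017).

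\bibitem{CM} B. Cook and \'A. Magyar, Diophantine equations in the primes, Invent. Math. {\bf 198}, 701--737 (2014).

\bibitem{DW} Y. Diao and L. Wurzinger, Improved bounds in Birch's theorem for forms in many variables, arXiv:2609.00757.

\bibitem{DY} Y. Diao and S. Yamagishi, Prime points on smooth hypersurfaces, arXiv:2610.09735.

\bibitem{Gre} B. Green, Quadratic forms in 8 prime variables, Geom. Funct. Anal. {\bf 35}, 1587--1637 (2025).

\bibitem{HB} D.~R. Heath-Brown, The density of rational points on non-singular hypersurfaces, Proc. Indian Acad. Sci. Math. Sci. {\bf 104}, 13--29 (1994).

\bibitem{Hua} L.~K. Hua, Additive theory of prime numbers, American Mathematical Society, Providence, RI, 1965.

\bibitem{IK} H. Iwaniec and E. Kowalski, Analytic number theory, American Mathematical Society, Providence, RI, 2004.

\bibitem{Liu} J. Liu, Integral points on quadrics with prime coordinates, Monatsh. Math. {\bf 164}, 439--465 (2011).

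\bibitem{LX} J. Liu and S. Xie, Forms in prime variables and differing degrees, arXiv preprint (2024).

\bibitem{LX2} J. Liu and S. Xie, Multiple Gauss sums, arXiv:2604.03347.

\bibitem{LZ} J. Liu and L. Zhao, On forms in prime variables, Trans. Amer. Math. Soc. {\bf 376}, 8621--8656 (2023).

\bibitem{Lov} S. Lovett, The analytic rank of tensors and its applications, Discrete Anal. 2019, Paper No. 7.

\bibitem{Mye} S.~L. Rydin Myerson, Quadratic forms and systems of forms in many variables, Invent. Math. {\bf 213}, 205--235 (2018).

\bibitem{Vin} I.~M. Vinogradov, Representation of an odd number as a sum of three primes, Dokl. Akad. Nauk SSSR {\bf 15}, 291--294 (1937).

\bibitem{Yam18} S. Yamagishi, Prime solutions to polynomial equations in many variables and differing degrees, Forum Math. Sigma {\bf 6}, e19 (2018).

\bibitem{Yam22} S. Yamagishi, Diophantine equations in primes: Density of prime points on affine hypersurfaces, Duke Math. J. {\bf 171}, 831--884 (2022).

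\bibitem{Zhao} L. Zhao, The quadratic form in nine prime variables, Nagoya Math. J. {\bf 223}, 21--65 (2016).

\end{thebibliography}
\end{document}
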